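\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\std}{\operatorname{std}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tSpin}{\widetilde{\operatorname{Spin}}}
\newcommand{\case}[1]{\medskip\noindent\textbf{Case #1.}}

\begin{document}

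\begin{abstract}
Let $G$ be a connected semisimple Lie group with finite center. We prove a character multiplicity duality for $G$ with no condition on the degree of the cover or on the infinitesimal character. At singular infinitesimal character the dual block lives on a partial flag variety. For covers of degree greater than two of $\Sp(2n,\R)$ and $\Spin(2n-1,2)$, and only for these, a duality reversing Cayley transforms is obstructed. There we show that, after a translation functor, each block is dual to a Serre subcategory of a block. This extends the duality of Crofts for double covers of spin groups of even rank at regular half-integral infinitesimal character.
\end{abstract}

\title[Vogan Duality for Finite Covers]{Vogan Duality for Arbitrary Finite Covers and Arbitrary Infinitesimal Character}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

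\subsection{Duality for Linear Groups}
The model for our main result (Theorem \ref{main}) is a theorem of Vogan \cite{IC4}. A block $\B$ of Harish-Chandra modules has two bases in the Grothendieck group, the standard and the irreducible modules. They are related by mutually inverse matrices:
\[
\std(\delta)=\sum_\gamma m(\gamma,\delta)\irr(\gamma),\qquad
\irr(\delta)=\sum_\gamma M(\gamma,\delta)\std(\gamma).
\]
Suppose the group is linear and the infinitesimal character is regular. Vogan finds a second group, a block $\B^\vee$, a bijection $\Psi:\B\to\B^\vee$ and a function $\epsilon:\B\to\{\pm1\}$ with
\begin{equation}\label{dual}
\begin{aligned}
M(\gamma,\delta)&=\epsilon(\gamma)\epsilon(\delta)\,m(\Psi\delta,\Psi\gamma),\\
m(\gamma,\delta)&=\epsilon(\gamma)\epsilon(\delta)\,M(\Psi\delta,\Psi\gamma).
\end{aligned}
\end{equation}
Adams, Barbasch and Vogan \cite{ABV} allow singular infinitesimal character by placing the dual objects on a partial flag variety.

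\subsection{Duality for Covering Groups}
The published nonlinear versions of \eqref{dual} concern two-fold covers at regular infinitesimal character. Renard and Trapa treat the metaplectic group \cite{RT1,RT2} and type $A$ \cite{RT3}. Adams and Trapa treat simply laced groups \cite{AT}. Crofts \cite{C} treats $\tSpin(p,q)$ for $p+q\equiv1\pmod4$ at half-integral infinitesimal character, and reports a computer verification for $F_4$.

Theorem \ref{main} applies to every connected semisimple group with finite center and to every infinitesimal character. For the groups $\tSpin(p,q)$ it removes the assumptions of even rank, half-integrality and regularity. It also gives dual blocks for all finite covers of $\operatorname{SU}(p,q)$, $\Spin^*(2n)$, $\Spin(2n,2)$, $E_{6(-14)}$ and $E_{7(-25)}$.

The higher covers of $\Sp(2n,\R)$ and $\Spin(2n-1,2)$ are different. For some of their blocks no bijection can reverse the Cayley transforms (Proposition \ref{obstruction}). We prove \eqref{dual} for them after a translation functor, with $\B^\vee$ a subset of a block that is closed under taking constituents of standard modules. However large the degree of $G$, the dual side needs only linear groups and their two-fold covers.

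\subsection{Overview}
Section \ref{secPrelim} describes the parameters and states the theorem.

Section \ref{secHecke} proves two formulas for the bar involution, valid for any cover (Theorem \ref{bar}). One computes its columns and the other its rows, and duality exchanges them. This replaces the recursive algorithms of \cite{IC3,RT3}. The nonintegral wall crossings play the same role as in \cite{RT3}. The column formula is modeled on those of Lusztig \cite{L1,L2} and Marberg \cite{Mar} for modules spanned by involutions. The row formula uses the contraction argument of \cite{KL,Spr}.

Section \ref{secSheets} shows that a bijection between parameters propagates along nonintegral Cayley transforms. This abstracts the principal class map of \cite{C} and the rigidity found in \cite{AT}. Section \ref{secSimple} uses it to factor the parameter sets of all simple groups, including those treated in the papers above.

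Section \ref{secDuality} identifies the remaining factors with open pieces of blocks of linear groups, passes to singular infinitesimal character, and finishes the proof. Vogan's theorem is the only duality theorem that we assume.

\subsection{Future Directions}
We do not treat disconnected groups, although they occur on the dual side. Also, Proposition \ref{obstruction} excludes only dualities compatible with Cayley transforms. We make no claim about purely numerical dual blocks in the two exceptional families.

\section{Preliminaries}\label{secPrelim}

\subsection{Notation}
Let $G$ be a group in Harish-Chandra's class and $K$ a maximal compact subgroup. We also write $K$ for its complexification. Let $\mathfrak h$ be the abstract Cartan subalgebra, $R$ the root system and $X$ the flag variety. Fix a coset $\Lambda=\lambda+\Z R$ in $\mathfrak h^*$. Write $R_0$ for its integral roots and $W_0$ for their Weyl group. In a simply laced system all roots are long.

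A connected group with simple Lie algebra may be replaced by a finite cover of the real points $G_{\rm lin}$ of a simply connected algebraic group. The group $\pi_1(G_{\rm lin})$ is trivial, $\Z_2$ or $\Z$, the last exactly in Hermitian type. The coroot of any long noncompact imaginary root generates it. A central character of $G$ gives a character $\chi$ of $\pi_1(G_{\rm lin})$, whose order we call the \emph{degree}.

\subsection{Cross Actions and Cayley Transforms}

\begin{definition}
A \emph{parameter} $\gamma$ is a $K$-conjugacy class of triples $(H,\iota,\Gamma)$. Here $H$ is a Cartan subgroup stable under the Cartan involution, and $\iota$ is an inner identification of $\mathfrak h$ with its complexified Lie algebra. For each $\mu\in\Lambda$ that is nonsingular on the imaginary roots, $\Gamma_\mu$ is an irreducible representation of $H$ with differential
\[
\mu+\rho_{\rm i}-2\rho_{\rm ic}.
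\]
The half sums are over the imaginary and compact imaginary roots positive on $\mu$. Any two $\Gamma_\mu$ must differ by the root lattice character that their differentials dictate.
\end{definition}

Let $\PP$ be the finite set of parameters. Put $H_K=H\cap K$, and let $\theta=\theta_\gamma$ be the Cartan involution transported to $R$. The \emph{cross action} of $w\in W_0$ replaces $(\iota,\Gamma_\mu)$ by $(\iota w^{-1},\Gamma_{w^{-1}\mu})$.

Let $\alpha$ be noncompact imaginary for $\gamma$, and choose $\mu$ making it simple among the imaginary roots. We draw an \emph{arrow} $\gamma\xrightarrow{\alpha}\delta$ if $(H_\delta,\iota_\delta)$ is the Cayley transform of $(H,\iota)$ through $\alpha$ and the two representations $\Gamma_\mu$ share a constituent on $H_K\cap H_\delta$. This relation is independent of $\mu$ and of the sign of $\alpha$, and it is $W_0$-equivariant. We say that $\alpha$ is \emph{active} at both ends. Let $c_\alpha\gamma$ be the sum of the parameters joined to $\gamma$ by an $\alpha$-arrow in either direction. They have involution $s_\alpha\theta_\gamma$.

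\begin{proposition}\label{basic}
\begin{enumerate}
\item[(a)] An imaginary root is active if and only if it is noncompact. Nonintegral imaginary roots are noncompact.
\item[(b)] For nonintegral $\alpha$ the $\alpha$-arrows are disjoint. For integral $\alpha$ they form disjoint strings $\gamma_1,\gamma_2\to\delta$ and $\gamma\to\delta_1,\delta_2$. The reflection $s_\alpha$ exchanges the two parameters at one end, and acts on a target by tensoring with $\alpha|_{H_K}$.
\item[(c)] If an integral root $\alpha$ is real or imaginary and is not active at $\gamma$, then $s_\alpha\gamma=\gamma$.
\item[(d)] Coherent continuation across the wall of $\alpha$ sends the standard character labeled $\gamma$ to $c_\alpha\gamma-\gamma$ if $\alpha$ is imaginary, and to $\gamma$ otherwise.
\item[(e)] If $\beta$ is integral and strongly orthogonal to $\theta\beta$, then $\theta\beta$ is integral and $s_\beta s_{\theta\beta}\gamma=\gamma$.
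\end{enumerate}
\end{proposition}

\begin{proof}
Parts (a)--(d) are the usual rank one computations and Hecht--Schmid identities, which do not depend on the degree of the cover. See \cite[\S4]{IC1}, \cite{RT3} and \cite[\S\S4, 7]{HMSW2}. In (e) the roots give a homomorphism from the simply connected group $\SL(2,\mathbb C)$ to $G$. So $\beta^\vee+\theta\beta^\vee$ is a cocharacter of $H_K$, and the Weyl element of $\operatorname{SU}(2)$ changes $\Gamma_\mu$ by a root lattice character, exactly as for linear groups.
\end{proof}

A \emph{system} over a root system $R_1\supset R_0$ is a finite $W_0$-set with equivariant involutions $\theta_\gamma$ of $R_1$ and equivariant arrows labeled by $R_1$. Isomorphisms preserve these data. An \emph{anti-isomorphism} is a $W_0$-equivariant bijection that negates the involutions and reverses the arrows. Root systems are identified through their reflections, so root lengths are ignored.

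A \emph{component} of $\PP$ is an equivalence class under cross actions and arrows. An \emph{$R'$-component} uses only reflections and arrows from a subsystem $R'$. A subsystem $R_1\subset R$ \emph{supports} a component if it contains $R_0$ and all active roots and is stable under all its involutions. The component is then a system over $R_1$.

\begin{lemma}\label{subgroup}
Let $R'$ be a closed $\theta_\gamma$-stable subsystem containing the imaginary roots of every parameter in the $R'$-component of $\gamma$. Let $G'$ be the inverse image in $G$ of the connected complex subgroup of maximal rank with roots $R'$. Then this $R'$-component is isomorphic to a component for $G'$.
\end{lemma}

\begin{proof}
The imaginary roots agree, so the same triples define parameters for $G$ and $G'$, with the same cross actions and arrows. An element of $K$ conjugating two of these triples matches their maps $\iota$. Hence it lies in $G'$.
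\end{proof}

In degree two, call the long roots \emph{metaplectic}, and in type $G_2$ the short roots as well.

\begin{proposition}[\cite{RT3,AT,ABPTV}]\label{double}
Let $G$ be simple and consider parameters of degree two.
\begin{enumerate}
\item[(a)] A real or imaginary metaplectic root $\alpha$ is active if and only if $\lambda(\alpha^\vee)\in\frac12+\Z$.
\item[(b)] Other active roots are integral. If $\sigma$ is real, integral and not metaplectic, the element $m_\sigma$ is central in $H$ and has square one. Whether $\sigma$ is active is decided by the sign $\Gamma_\mu(m_\sigma)$, and exactly one sign makes it active.
\item[(c)] For a long root $\beta$ we have $2\lambda(\beta^\vee+\theta\beta^\vee)\equiv\beta(\theta\beta^\vee)\pmod 2$.
\item[(d)] Let $R$ be simply laced. A pair $(H,\iota)$ carries a parameter if (c) holds and $\lambda(\alpha^\vee)$ lies in $\Z$ for compact $\alpha$ and in $\frac12+\Z$ for noncompact $\alpha$.
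\end{enumerate}
\end{proposition}

Following \cite{AT}, let $R_{1/2}$ consist of $R_0$ and the metaplectic roots with $\lambda(\alpha^\vee)\in\frac12+\Z$. It is a $\theta$-stable root system, so it supports every component of degree two.

\subsection{Localization}
Let $C$ be a chamber of $R$ and let $\mu\in\Lambda$ have real part in $C$. A parameter $\gamma$ determines a $K$-orbit $j:Q_\gamma\hookrightarrow X$ and an irreducible equivariant twisted connection $\LL_\gamma$ on it. The global sections of $j_!\LL_\gamma$ and $j_{!*}\LL_\gamma$ are $\std(\gamma)$ and its Langlands quotient $\irr(\gamma)$ \cite{IC3,HMSW1}. The matrices $m$ and $M$ depend on $\mu$ only through $C$.

Fix a simple root $\alpha$ of $C$. Write $\delta\prec\gamma$ if $\delta\xrightarrow{\alpha}\gamma$, or if $\alpha$ is integral and complex, $\theta_\gamma\alpha<0$ and $\delta=s_\alpha\gamma$. An integral $\alpha$ lies in the $\tau$-invariant $\tau(\gamma)$ exactly when it is compact for $\gamma$ or some $\delta\prec\gamma$ exists.

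\begin{lemma}\label{rational}
For $G$ semisimple there is a rational $\lambda^1$ with the same integral roots, an isomorphic system of parameters, and the same matrices in every chamber.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda^0+\sum t_i\nu_i$, with $\lambda^0,\nu_i$ rational and $1,t_1,t_2,\dots$ linearly independent over $\mathbb Q$. Let $\nu$ be a generic rational combination of the $\nu_i$, and put $\lambda^1=\lambda^0+\nu/N$ for a large prime $N$. The weights of $H_K$ lie in a fixed lattice. Hence every parameter for $\lambda$ or $\lambda^1$ has $\theta\nu=-\nu$, and so $\theta\nu_i=-\nu_i$ for all $i$. Twisting on the vector part of $H$ identifies the two systems. In both, the integral roots and the active roots are orthogonal to $\nu$.

The other walls change neither standard nor irreducible characters, by Proposition \ref{basic}(d) and the translation principle. So we may assume $\nu\in\overline C$. All the $Q_\gamma$ then lie over the open $K$-orbit of the partial flag variety defined by $\nu$. The multiplicities can therefore be computed in one fiber. On that fiber the twist $\lambda^1-\lambda$ is equivariantly trivial.
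\end{proof}

\subsection{Character Multiplicity Duality}
Now let $\mu\in\Lambda$ be arbitrary. Choose $C$ whose closure contains $\operatorname{Re}\mu+t\operatorname{Im}\mu$ for small $t>0$, and let $S$ be the set of simple roots that are singular for $\mu$. Translation to $\mu$ kills $\irr(\gamma)$ unless $\gamma$ lies in
\[
\D_\mu=\{\gamma\in\PP\mid\tau(\gamma)\cap S=\emptyset\}.
\]
The translates of $\std(\gamma)$ and $\irr(\gamma)$ for $\gamma\in\D_\mu$ are the standard and irreducible modules of infinitesimal character $\mu$ \cite[\S9]{HMSW2}. Thus the matrix $m$ of $\D_\mu$ is a submatrix of the regular one, and $M$ is its inverse.

The dual objects are defined at regular infinitesimal character. For a set $S$ of integral simple roots put
\[
\D^S=\{\gamma\in\PP\mid S\subset\tau(\gamma)\}.
\]
These are the parameters whose irreducible sheaves are pulled back, up to a fixed line bundle, along $\pi:X\to X_S$. Let $k$ be the inclusion of $\pi^{-1}\pi(Q_\gamma)$, and let $\std^S(\gamma)$ be the class of $k_!k^*j_{!*}\LL_\gamma$. This is the pullback of a standard object of $X_S$. The matrices $m$ and $M$ of $\D^S$ are those relating $\std^S$ and $\irr$ (see Lemma \ref{partial}). For $S=\emptyset$ nothing changes.

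In either setting, a subset is \emph{closed} if it contains $\gamma$ whenever it contains $\delta$ and $m(\gamma,\delta)\ne0$. A \emph{block} is a class of the equivalence relation generated by $m(\gamma,\delta)\neq0$.

\begin{definition}
A central character is \emph{exceptional} if it has degree greater than two on a simple factor with Lie algebra $\mathfrak{sp}(2n,\R)$ or $\mathfrak{so}(2n-1,2)$, where $n\ge2$.
\end{definition}

\begin{theorem}\label{main}
Let $G$ be a connected semisimple Lie group with finite center. Fix a central character $\zeta$ and any $\mu\in\mathfrak h^*$.
\begin{enumerate}
\item[(a)] Suppose $\zeta$ is not exceptional, and let $\B\subset\D_\mu$ be a block with central character $\zeta$. Then there are a group $G^\vee$, a block $\B^\vee\subset\D^S$ for $G^\vee$, and a bijection $\Psi:\B\to\B^\vee$ satisfying \eqref{dual}. The group $G^\vee$ is a product of linear groups and two-fold covers of linear groups. The set $S$ corresponds to the singular simple roots of $\mu$.
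\item[(b)] Suppose $\zeta$ is exceptional. There is $\varpi\in\Z R$, orthogonal to all integral roots, such that (a) holds for every block in $\D_{\mu+\varpi}$ with central character $\zeta$, except that $\B^\vee$ is a closed subset of a block.
\end{enumerate}
\end{theorem}

In (b), translation from $\mu+\varpi$ to $\mu$ is an equivalence of categories. So the multiplicities for $G^\vee$ also give the irreducible characters at $\mu$, through Proposition \ref{basic}(d).

We use the linear case in the following form.

\begin{theorem}[\cite{IC4}, Theorems 1.15 and 13.13]\label{vogan}
Let $\B$ be a block with regular infinitesimal character for the real points of a connected reductive algebraic group. There are a linear group with root system $R_0^\vee$, a block $\B^\vee$ and a bijection $\Psi$ satisfying \eqref{dual}. The $\tau$-invariants of $\gamma$ and $\Psi\gamma$ are complementary.
\end{theorem}

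\section{Hecke Modules}\label{secHecke}

\subsection{Wall Crossing}
By Lemma \ref{rational} we take $\lambda$ rational until Section \ref{ssFinal}. Our sheaves then underlie mixed Hodge modules (\cite{Sa}; see \cite[\S2]{DV} for the twisted formalism). We allow half Tate twists and give each $\LL_\gamma$ weight zero. The class of a mixed module $\mathcal F$ is $\sum_k(-u)^{-k}[\operatorname{gr}^W_k\mathcal F]$. For each chamber we regard this as an element of $\M=\Z[u^{\pm1}]\PP$, by identifying $[j_!\LL_\gamma]$ with $\gamma$. Setting $u=-1$ forgets the weights.

Hermitian duality gives a bar involution with $\bar u=u^{-1}$ and $\bar\gamma=[j_*\LL_\gamma]$. It depends on the chamber and is unitriangular with respect to orbit dimension. The class $L_\gamma$ of $j_{!*}\LL_\gamma$ is the unique bar invariant element of $\gamma+u\Z[u]\PP$.

For chambers $C,C'$, consider the variety of pairs of Borel subalgebras in the corresponding relative position. The normalized intertwining functor $p_{2!}p_1^*$, followed by tensoring with a line bundle, induces an operator $T_{C',C}$ on $\M$ \cite{BB,HMSW2}. These operators compose along minimal galleries, and $\overline{T_{C',C}}=T_{C,C'}^{-1}$. At $u=-1$ they give coherent continuation. By Proposition \ref{basic}(d),
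\begin{equation}\label{diag}
\text{the coefficient of $\gamma$ in $T_{C',C}\gamma$ equals $\pm1$ at $u=-1$.}
\end{equation}

\begin{proposition}\label{wall}
Let $\alpha$ be simple for $C$. Put $T=T_{s_\alpha C,C}$ and $\ell_\gamma=\gamma+u\sum_{\delta\prec\gamma}\delta$.
\begin{enumerate}
\item[(a)] If $\alpha$ is nonintegral, $T$ exchanges $\ell_\gamma$ and $\ell_\delta$ for each arrow $\gamma\xrightarrow\alpha\delta$, and fixes the other $\ell_\gamma$.
\item[(b)] If $\alpha$ is integral, $T=s_\alpha(U-u)$, where
\[
U\ell_\gamma=\begin{cases}(u+u^{-1})\ell_\gamma&\alpha\in\tau(\gamma),\\ \sum_{\delta\succ\gamma}\ell_\delta&\alpha\notin\tau(\gamma).\end{cases}
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\pi:X\to X_{\{\alpha\}}$. The functor commutes with extension by zero from the preimage of an orbit, so we compute on a fiber $\mathbb P^1$. There the $\ell_\gamma$ are the classes of the irreducible equivariant modules, since each point module in $j_!\LL_\gamma$ has weight $-1$.

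For nonintegral $\alpha$ the functor agrees with its $*$-version. It is an exact equivalence preserving weights, and so it permutes the irreducibles. For integral $\alpha$ it fits in a triangle with $\pi^*\pi_*$ and the identity, which contribute $U$ and $u$. The functor $\pi^*\pi_*$ multiplies a pulled back module by $u+u^{-1}$ and kills a clean one. It sends a point module to the sum of the pulled back irreducibles above it. In both cases the labels are read off at $u=-1$ from Proposition \ref{basic}(d).
\end{proof}

In particular, the walls outside a supporting subsystem act as the identity on the span of a component.

\subsection{The Bar Involution}

\begin{theorem}\label{bar}
Fix $\gamma\in\PP$, put $\theta=\theta_\gamma$, and take the bar involution in the chamber $C$.
\begin{enumerate}
\item[(a)] $T_{\theta C,C}\,\bar\gamma=\pm u^k\gamma$ for some $k\in\Z$.
\item[(b)] For $\delta\neq\gamma$, the coefficient of $\gamma$ in $T_{-\theta C,C}\,\bar\delta$ is zero.
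\end{enumerate}
\end{theorem}

\begin{proof}
(a) We use induction on the distance from $C$ to $\theta C$. Suppose some simple root $\alpha$ is complex with $\theta\alpha<0$, and put $C_1=s_\alpha C$. Then
\[
T_{\theta C,C}=T_{\theta C,\theta C_1}T_{\theta C_1,C_1}T_{C_1,C}.
\]
By Proposition \ref{wall}, both $T_{\theta C,\theta C_1}$ and $T_{C,C_1}$ fix $\gamma$. Applying the bar to the second statement shows that $T_{C_1,C}$ carries $\bar\gamma$ for $C$ to $\bar\gamma$ for $C_1$. So the assertion follows from the one for $C_1$.

If there is no such $\alpha$, the real roots are spanned by a set $I$ of simple roots, and $\theta$ preserves the other positive roots. Then $Q_\gamma$ lies over a closed orbit in $X_I$. Passing to a fiber, we may assume that $\theta=-1$ on the roots, so that $Q_\gamma$ is open and affine.

Tensor $j_*\LL_\gamma$ with a line bundle to make its twist regular and antidominant. Its only cohomology is then a principal series, ordered so as to have a Langlands quotient. This is also the space of sections of some $j_!\LL$ with dominant twist. For regular twists $R\Gamma$ is a derived equivalence compatible with the intertwining functors \cite{BB}. Hence the intertwining functor takes $j_*\LL_\gamma$ to $j_!\LL$. A mixed structure on $j_!\LL$ is the extension by zero of its restriction, so $T_{\theta C,C}\bar\gamma=\pm u^k\gamma'$ for some parameter $\gamma'$. By \eqref{diag}, $\gamma'=\gamma$.

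(b) Let $x,x'$ be the Borel subalgebras attached to $(H,\iota)$ and the chambers $C,-\theta C$. Let $Y$ be the orbit of $x$ under the unipotent radical of $x'$. Up to shift and Tate twist, the stalk at $x'$ of the transform of $\mathcal F$ is $R\Gamma_c(Y,\mathcal F|_Y)$.

The cell $Y$ is a torsor for the unipotent group with roots $\beta$ such that neither $\beta$ nor $\theta\beta$ occurs in $x$. This trivializes the twist on $Y$, equivariantly for $H_K$ up to a fixed character. If a cocharacter $\xi$ is positive on the roots not in $x$, then a multiple of $\xi+\theta\xi$ is a cocharacter of $H_K$ contracting $Y$ to $x$. By \cite{Spr}, $R\Gamma_c(Y,\mathcal F|_Y)$ is the costalk of $\mathcal F|_Y$ at $x$.

The remaining tangent directions at $x$ are the roots $\beta$ with $\theta\beta$ in $x$. They are tangent to $Kx$, because $X_\beta+\theta X_\beta\in\mathfrak k$. Thus $K\times Y\to X$ is smooth near $x$, and the costalks of $\mathcal F|_Y$ and $\mathcal F$ at $x$ agree up to shift and twist.

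Now take $\mathcal F=j_*\LL_\delta$. Its costalk at $x$ vanishes unless $x\in Q_\delta$, and then it is the irreducible $H_K$-module that defines $\LL_\delta$. So $\gamma$ occurs in $T_{-\theta C,C}\bar\delta$ for at most one $\delta$. By \eqref{diag}, it occurs for $\delta=\gamma$.
\end{proof}

By (a), the span of each component is stable under the bar. Hence every component is a union of blocks.

\subsection{Comparison of Components}

\begin{theorem}\label{compare}
Let $\B$ be a component for $G$ supported on $R_1$, and let $\B'$ be a component for a group $G'$ with root system $R_1$. Fix a chamber $C$ of $R$, and for $G'$ use the chamber of $R_1$ containing it.
\begin{enumerate}
\item[(a)] An isomorphism $\B\to\B'$ preserves $m$, $M$ and $\tau$-invariants.
\item[(b)] An anti-isomorphism $\gamma\mapsto\gamma'$ satisfies \eqref{dual} and complements $\tau$-invariants.
\end{enumerate}
\end{theorem}

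\begin{proof}
The statements about $\tau$ follow from its description in terms of $\prec$. A minimal gallery for $R$ induces one for $R_1$, and the other walls act trivially. So an isomorphism intertwines the operators $T$. It intertwines the bar involutions by Theorem \ref{bar}(a), in which the scalar is fixed by unitriangularity. This proves (a).

For (b), put $\epsilon_C(\gamma)=(-1)^{\dim Q_{\gamma'}}$. Define a bilinear pairing by $\langle\gamma,\gamma'\rangle_C=\epsilon_C(\gamma)$ and $\langle\gamma,\delta'\rangle_C=0$ for $\delta\ne\gamma$. We claim that for a simple root $\alpha$ lying in $R_1$,
\begin{equation}\label{adjoint}
\langle Tx,T'y\rangle_{s_\alpha C}=-\langle x,y\rangle_C.
\end{equation}
The anti-isomorphism reverses $\prec$, and $\epsilon_C$ changes sign along $\prec$. Therefore $\langle\ell_\gamma,\ell_{\delta'}\rangle_C=\langle\gamma,\delta'\rangle_C$.

If $\alpha$ is integral, the adjoint of $U$ is thus $u+u^{-1}-U'$. Now \eqref{adjoint} follows from $(u^{-1}-U')(U'-u)=-1$ and $\epsilon_{s_\alpha C}(s_\alpha\gamma)=\epsilon_C(\gamma)$.

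If $\alpha$ is nonintegral, $T$ and $T'$ permute the $\ell$'s in the same way. When $\alpha$ is complex, crossing the wall changes $\dim Q_{\gamma'}$ by one. Otherwise $\alpha$ is imaginary for $\gamma$ or for $\gamma'$, hence active for both, and following the arrow changes the dimension by one. This proves \eqref{adjoint}.

Since $\theta_{\gamma'}=-\theta_\gamma$, part (a) of Theorem \ref{bar} for $\gamma$ and part (b) for $\gamma'$ involve the same chamber $\theta_\gamma C$. For $\delta\ne\gamma$ they give
\[
\langle\bar\gamma,\overline{\delta'}\rangle_C=\pm u^k\langle\gamma,T'_{\theta_\gamma C,C}\overline{\delta'}\rangle_{\theta_\gamma C}=0.
\]
So the two bar matrices are inverse transposes up to diagonal factors. Both are unitriangular, which forces $\langle\bar\gamma,\overline{\gamma'}\rangle_C=\epsilon_C(\gamma)$. Hence $\langle\bar x,\bar y\rangle_C=\overline{\langle x,y\rangle_C}$.

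It follows that $\langle L_\gamma,L_{\delta'}\rangle_C$ is bar invariant. It lies in $\langle\gamma,\delta'\rangle_C+u\Z[u]$, so it equals $\langle\gamma,\delta'\rangle_C$. At $u=-1$ this is \eqref{dual}.
\end{proof}

\section{Nonintegral Cayley Transforms}\label{secSheets}

\subsection{Relations in Rank Two}
Two roots \emph{span} the subsystem of all roots in their plane. The two minimal galleries around the corresponding face give the same operator $T$.

\begin{lemma}\label{ranktwo}
\begin{enumerate}
\item[(a)] If $\alpha,\beta$ span $A_1\times A_1$, then $c_\alpha c_\beta=c_\beta c_\alpha$.
\item[(b)] Let $\alpha,\beta$ be long, nonintegral and imaginary for $\gamma$, and span a $B_2$ with integral short roots. Then $c_\alpha c_\beta\gamma=c_\beta c_\alpha(s_\alpha s_\beta)\gamma$.
\item[(c)] Let $\beta$ be integral and $\theta_\gamma\beta$ nonintegral. If they span $A_2$ and $\beta-\theta_\gamma\beta$ is a root, then that root is active at $\gamma$.
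\end{enumerate}
\end{lemma}

\begin{proof}
(a) Both sides kill $\gamma$ if either root is complex for it. Otherwise, consider the part of $T\gamma$ with involution $s_\alpha\theta_\gamma$ in Proposition \ref{wall}. It is $c_\alpha\gamma$ for imaginary $\alpha$ and $(1-u^2)c_\alpha\gamma$ for real $\alpha$. Now compare the terms with involution $s_\alpha s_\beta\theta_\gamma$ along the two galleries.

(b) One short root $\sigma$ is noncompact and the other, $\sigma'$, is compact. So $s_\alpha s_\beta\gamma=s_\sigma\gamma$. Apply Proposition \ref{basic}(d) along the walls $\alpha,\sigma,\beta,\sigma'$, and then in the reverse order. The terms for which the whole plane is real give
\[
c_\beta c_\alpha\gamma+c_\alpha c_\beta\gamma=c_{\sigma'}c_\sigma\gamma.
\]
The right side is unchanged if $\gamma$ is replaced by $s_\sigma\gamma$. If $s_\sigma\gamma\neq\gamma$, then $c_\beta c_\alpha s_\sigma\gamma$ is one of its two terms and differs from $c_\beta c_\alpha\gamma$, as required.

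If $s_\sigma\gamma=\gamma$, then $c_\sigma\gamma$ has two terms, exchanged by $s_\sigma$. Each therefore has a single $\sigma'$-transform, which is fixed by $s_{\sigma'}$. But $s_{\sigma'}$ exchanges the two terms on the left, so these are equal.

(c) If not, the two nonintegral walls of this $A_2$ fix both $\gamma$ and $s_\beta\gamma$. The two galleries cross the wall of $\beta$ with opposite signs of $\theta_\gamma\beta$. They therefore send $\gamma$ to $\gamma$ and to $\gamma+(u^{-1}-u)s_\beta\gamma$, a contradiction.
\end{proof}

\subsection{Sheets}
Consider a root system without $G_2$ factors in which all nonintegral roots are long. Assume that the plane of any two nonproportional nonintegral roots contains no further nonintegral root, up to sign.

\begin{definition}
A \emph{sheet} is a finite $W_0$-set with equivariant involutions $\theta_\gamma$ and equivariant operators $c_\alpha=c_{-\alpha}$, for $\alpha$ nonintegral, satisfying the following conditions.
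\begin{enumerate}
\item[(S1)] $c_\alpha$ is an involution of the set on which $\alpha$ is real or imaginary. It replaces $\theta$ by $s_\alpha\theta$.
\item[(S2)] The reflection in a long integral root fixes every element for which that root is real or imaginary.
\item[(S3)] If $\alpha,\beta$ are orthogonal and imaginary, then $c_\alpha c_\beta=c_\beta c_\alpha z$. Here $z=s_\alpha s_\beta$ if they span $B_2$, and $z=1$ otherwise.
\end{enumerate}
An element is \emph{minimal} if it has no nonintegral real root, and \emph{maximal} if it has no nonintegral imaginary root.
\end{definition}

Inverting (S3) gives the same relation for real roots. So negating all the involutions of a sheet gives another sheet. The \emph{fiber} over $\theta$ is the set of elements with involution $\theta$. The operators $c_\alpha$ are bijections between fibers.

\begin{lemma}\label{sheet}
Every $W_0$-equivariant bijection between the minimal elements of two sheets that preserves involutions extends to an isomorphism. In a connected sheet the minimal elements form one $W_0$-orbit, and so do the maximal elements.
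\end{lemma}

\begin{proof}
Extend the bijection $f$ by induction on the dimension of the $(-1)$-eigenspace. Put $f(\gamma)=c_\alpha f(c_\alpha\gamma)$ for a nonintegral real root $\alpha$, and let $\beta$ be another such root. If $\beta$ is not orthogonal to $\alpha$, a long integral real reflection exchanges $\pm\alpha$ and $\pm\beta$. It acts trivially on the fibers over $\theta_\gamma$, so the two definitions agree. If the roots are orthogonal, (S3) and the inductive hypothesis give
\[
c_\alpha f(c_\alpha\gamma)=c_\alpha c_\beta f(c_\beta c_\alpha\gamma)=c_\beta c_\alpha f(c_\alpha c_\beta\gamma)=c_\beta f(c_\beta\gamma).
\]
Thus $f$ is well defined, and hence equivariant.

The same two cases show inductively that all descending paths from $\gamma$ end in a single $W_0$-orbit of minimal elements. This gives the second assertion for minimal elements. Negating the involutions gives it for maximal ones.
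\end{proof}

\subsection{Simply Laced Factors}
Let $R''$ be simply laced, with $(\alpha,\alpha)=2$, and let $\kappa:\Z R''\to\Z_2$ be a homomorphism. Declare the even roots to be integral. Let $\I(R'',\kappa)$ be the set of automorphisms $\theta$ of $R''$ with $\theta^2=1$ and
\begin{equation}\label{cong}
\kappa(x+\theta x)\equiv(x,\theta x)\pmod 2\qquad(x\in\Z R'').
\end{equation}
It is a system under conjugation by $W_0$, with arrows $\theta\to s_\alpha\theta$ for odd imaginary $\alpha$. The map $\theta\mapsto-\theta$ is an anti-automorphism.

\begin{lemma}\label{lift}
Each $\theta\in\I(R'',\kappa)$ comes from a Cartan subalgebra of a real form, in such a way that the noncompact imaginary roots are the odd ones.
\end{lemma}

\begin{proof}
We use the standard lift of a lattice isometry \cite{FK,Lep}. The Lie algebra is built from a central extension of $\Z R''$ by $\pm1$ with commutator $(-1)^{(x,y)}$. Choose a lift $\hat\theta$ that fixes the preimage of $(\Z R'')^\theta$ pointwise. It fixes $\hat x\cdot\hat\theta\hat x$, and so $\hat\theta^2\hat x=(-1)^{(x,\theta x)}\hat x$. By \eqref{cong}, $\hat\theta\cdot(-1)^\kappa$ is an involution. Take it as the Cartan involution.
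\end{proof}

\begin{proposition}\label{rigid}
Suppose that $R$ is simply laced, or that $G$ is simple, $R\ne G_2$ and the degree is two. Let $\B$ be a component supported on a product $R'\times R''$ of $\theta$-stable systems, where $R''$ consists of long roots. Suppose that for some $\kappa$:
\begin{enumerate}
\item[(i)] the integral roots of $R''$ are the even ones;
\item[(ii)] each $\theta_\gamma|_{R''}$ satisfies \eqref{cong};
\item[(iii)] a real or imaginary root of $R''$ is active if and only if it is odd.
\end{enumerate}
Then $\B$ is the product of any one of its $R'$-components and a component of $\I(R'',\kappa)$.
\end{proposition}

\begin{proof}
If two long active roots span $B_2$, its short roots are integral by Proposition \ref{double}(a), so neither long root lies in $R''$. Thus Lemma \ref{ranktwo}(a) applies to any two orthogonal active roots one of which lies in $R''$. It follows that the $R''$-components are sheets, and that operations from $R'$ and $R''$ commute.

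It remains to show that $\theta$ is injective on each $R''$-component. Since operations from different factors commute, we may assume that $\theta$ is transitive on the irreducible factors of $R''$.

We first find a minimal or maximal element whose involution preserves $\kappa$. Start with a minimal one. No root has $(\beta,\theta\beta)=1$, since $\beta-\theta\beta$ would be an odd real root. So if $\theta$ does not preserve $\kappa$, some root has $(\beta,\theta\beta)=-1$. Lemma \ref{lift} realizes $-\theta$ on a maximally split Cartan subalgebra, whose restricted root system is then nonreduced. The real form is therefore $\mathfrak{su}(p,q)$ with $p\ne q$, $\mathfrak{so}^*(4k+2)$, or $\mathfrak e_{6(-14)}$. In each case $-\theta$ is a product of reflections in orthogonal roots of the form $\beta+\theta\beta$. These roots are odd by \eqref{cong}. Their arrows lead to the involution $-1$, which is maximal and preserves $\kappa$.

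By Lemma \ref{sheet}, the fiber over the involution $\theta$ just found is one orbit of its centralizer in the integral Weyl group of $R''$. This centralizer is generated by real reflections, imaginary reflections, and products $s_\beta s_{\theta\beta}$ with $\beta\perp\theta\beta$ \cite[Proposition 3.12]{IC4}. All act trivially by Proposition \ref{basic}(c),(e). So this fiber is a single point, and hence so is every fiber.
\end{proof}

\begin{definition}
A system is \emph{tame} if it is isomorphic to a component for a group with the same root system, and one of the following holds. Either that group is linear, or the system is also anti-isomorphic to a component for a product of linear groups and two-fold covers with the same root system.
\end{definition}

\begin{corollary}\label{Itame}
Every component of $\I(R'',\kappa)$ is tame.
\end{corollary}

\begin{proof}
Take the real form of Lemma \ref{lift} in the simply connected complex group. Replace each simple factor by its nonlinear double cover if it has one. The other factors have no real or noncompact roots. Choose $\lambda$ with $2\lambda\equiv\kappa$. By \eqref{cong} and Proposition \ref{double}(d), there is a parameter over $\theta$ that is genuine on each covered factor. Proposition \ref{rigid} identifies its component with that of $\theta$. Now do the same for $-\theta$.
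\end{proof}

\section{Components for Simple Groups}\label{secSimple}

\subsection{Factorization}
The \emph{holomorphic} components are those in Case IV of Section \ref{ssC} and Case I of Section \ref{ssB}.

\begin{theorem}\label{factor}
Let $G$ be connected and simple. Over a suitable supporting subsystem, each component is a product of tame systems and at most one holomorphic component. A holomorphic factor occurs only for an exceptional central character.
\end{theorem}

There is nothing to prove in degree one. The rest of this section treats $\chi\ne1$, with $\SL(2,\R)$ regarded as simply laced.

\subsection{Simply Laced Groups and $G_2$}
Let $R$ be simply laced. In degree two, apply Proposition \ref{rigid} and Corollary \ref{Itame} with $R''=R_{1/2}$ and $\kappa=2\lambda$.

Suppose the degree is greater than two, so that $\pi_1(G_{\rm lin})=\Z$. All noncompact roots are nonintegral. No set of roots generates $\mathfrak{sl}(3,\R)$ or $\mathfrak{sl}(4,\R)$, since there the loop of a noncompact root has order two. In particular, nonproportional real roots are orthogonal.

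Choose $\gamma_0$ in the component with no incoming arrow, and let $\beta$ be integral and complex for $\gamma_0$. The value $(\beta,\theta\beta)=-1$ would give $\mathfrak{sl}(3,\R)$. The value $1$ would give $\mathfrak{su}(2,1)$, in which $\beta^\vee+\theta\beta^\vee$ generates the fundamental group. Then $\theta\beta$ would be nonintegral, and Lemma \ref{ranktwo}(c) would give an incoming arrow. Hence $\beta\perp\theta\beta$, and $\theta\beta$ is integral. Moreover $\beta$ is orthogonal to every noncompact root $\alpha$, since otherwise $\alpha,\beta,\theta\beta$ would generate $\mathfrak{sl}(4,\R)$.

Let $R_n$ be the sum of the irreducible factors of the imaginary root system of $\gamma_0$ that contain noncompact roots. We have shown that $R''=R_n\cup R_0$ is the $\theta$-stable product of $R_n$ and an integral system. Let $\kappa$ be the noncompact grading on $R_n$ and zero on the other factor. Then \eqref{cong} holds at $\gamma_0$.

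Consider the parameters $c_{\alpha_k}\cdots c_{\alpha_1}\gamma_0$, for orthogonal odd roots $\alpha_i\in R_n$. Their real roots are the $\pm\alpha_i$ and the real roots of $\gamma_0$. By Lemma \ref{ranktwo}(a), the former are active and lead back to parameters of the same form, while the latter are inactive. So the $W_0$-translates of these parameters make up the whole component. It is supported on $R''$, and Proposition \ref{rigid} applies.

Finally let $R=G_2$. Then $G$ is split and the degree is two. The group $H_K$ of the split Cartan subgroup is quaternion \cite{ABPTV}, so the fiber over $-1$ is a point. Every parameter ascends to that fiber, and arrows are bijections between fibers by Proposition \ref{double}(a). Thus a parameter is determined by its involution.

If $R_{1/2}\neq R$, then $R_{1/2}$ is simply laced, and we obtain the component of $-1$ in $\I(R_{1/2},2\lambda)$. If $R_0=R$, we obtain a point, anti-isomorphic to the component for compact $G_2$. Otherwise the involutions are $\pm1$ and the four nonintegral reflections, and negation is an anti-automorphism.

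\subsection{Type $C$}\label{ssC}
In types $B$ and $C$ we use the usual coordinates, as in the diagrams of \cite{C}. An index $i$ is \emph{imaginary} if $\theta e_i=e_i$ and \emph{real} if $\theta e_i=-e_i$. The other indices form \emph{pairs}, with $\theta e_i=\pm e_j$. Congruences are modulo $\Z$.

Let $G$ cover $\Sp(2n,\R)$, and let $\chi$ be the restriction of the character $\det^a$ of $K$. An imaginary index has a sign $\varepsilon_i$, recording which $K$-stable Lagrangian subspace contains its weight vector. The involution and these signs determine $(H,\iota)$ up to $K$. Parameters exist over them exactly when
\begin{equation}\label{congC}
\varepsilon_i\lambda_i\equiv a\ \text{ for imaginary } i,\qquad \lambda_i\pm\lambda_j\equiv0\ \text{ when }\theta e_i=\pm e_j.
\end{equation}
For a real index let $m_i\in H_K$ be the lift of the positive rotation through $\pi$ in the $i$th symplectic plane. Put
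\[
\eta_i=\Gamma_\mu(m_i)e^{-\pi\sqrt{-1}\mu_i}.
\]
This is independent of $\mu$, and it can be either square root of $e^{2\pi\sqrt{-1}(a-\lambda_i)}$. So parameters are the same as triples $(\theta,\varepsilon,\eta)$. The cross action permutes these data, and a sign change of $e_i$ multiplies $\varepsilon_i$ by $-1$ and $\eta_i$ by $e^{2\pi\sqrt{-1}\lambda_i}$. An arrow does not change the data at indices not involved in its root.

Group the indices by the class of $\pm\lambda_i$. By \eqref{congC}, the corresponding product of systems of type $C$ supports each component. By Lemma \ref{subgroup} we may therefore assume that all $\lambda_i\equiv c$, after changing signs of coordinates.

\case{I} $c\not\equiv0,\pm a$. There are no imaginary indices, for $G$ or for the linear group. So $\det^{-a}$ has zero differential on every $H_K$ that occurs. Tensoring with it identifies the system with that of $\Sp(2n,\R)$.

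\case{II} $c\equiv0$. Again there are no imaginary indices, and we may rescale the $\eta_i$ to be signs. The only noncompact roots are the imaginary roots of pairs. The reflection in such a root fixes the parameter, so it exchanges two targets. These must be the two with $\eta_i\ne\eta_j$.

For $\Sp(p,q)$ at integral $\lambda$, a parameter is an involution without real indices, together with a sign at each imaginary index. Its arrows turn two opposite signs into a pair. Thus $\theta\mapsto-\theta$, keeping the signs, is an anti-isomorphism onto the union of these systems for $p+q=n$ (compare \cite{RT2}).

\case{III} $c\equiv a\equiv\frac12$. This is the case of \cite{RT1}. Here $\eta_i=\pm1$, and $W_0=W(D_n)$ acts on $\varepsilon$ and $\eta$ in the same way. The root $e_i\mp e_j$ joins a pair to the two parameters in which $i,j$ are both imaginary, or both real, and have signs with product $\mp1$. For imaginary indices this is the condition of noncompactness. For real indices it follows as in Case II.

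Suppose there are $r$ imaginary indices and $2e_i$ is simple among the imaginary roots. The $i$th coordinate of $\rho_{\rm i}-2\rho_{\rm ic}$ has the parity of $r$. So the arrow labeled $2e_i$ produces $\eta_i=(-1)^r\varepsilon_i$. The number of real indices has the parity of $n-r$. Hence
\[
\theta'=-\theta,\qquad\varepsilon'=\eta,\qquad\eta'=(-1)^{n+1}\varepsilon
\]
defines an anti-automorphism.

\case{IV} $c\equiv\pm a$ and $2a\not\equiv0$. We choose signs so that $c\equiv a$. These components are holomorphic, and we put $\varpi_0=e_1+\dots+e_n$.

\subsection{Type $B$}\label{ssB}
Let $G$ cover $\Spin(p,q)$, with $p+q=2n+1$ and $p,q\ge2$. Let $V_+\oplus V_-$ be the $K$-stable decomposition of the natural module. Consider the contributions to $(\dim V_+,\dim V_-)$. A real index contributes $(1,1)$, a pair $(2,2)$, an imaginary index $(2,0)$ or $(0,2)$, and the zero weight $(1,0)$ or $(0,1)$. All such data with total $(p,q)$ occur, and they determine $(H,\iota)$ up to $\operatorname O(p)\times\operatorname O(q)$. This gives one $K$-class if there is a real index, and two otherwise. Modulo its identity component and the center of $G$, the group $H_K$ is the group of even subsets of the real indices.

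Fix the central character. It prescribes classes $b_\pm$ for the coordinates of the weights of $\mathfrak{so}(V_\pm)$. Parameters exist exactly when
\begin{equation}\label{congB}
\begin{aligned}
\lambda_i+\tfrac12&\equiv b_\pm&&\text{for an imaginary index in }V_\pm,\\
\lambda_i\pm\lambda_j&\equiv b_++b_-&&\text{when }\theta e_i=\pm e_j.
\end{aligned}
\end{equation}
If $q=2$, then $b_-$ appears here with a sign. That sign records which isotropic line of $V_-$ contains the projection of the $i$th weight vector.

\begin{definition}
Partition $m$ indices into sets $I$ and $J$, and declare $B_I\times B_J\subset B_m$ to be integral. Let $d(\theta)$ be the number of imaginary indices in $I$ minus the number in $J$. For consecutive integers $d_1,d_2$ in either order, a \emph{bicolored system} is a system over $B_m$ with the following properties.
\begin{enumerate}
\item[(B1)] Its involutions are those whose pairs join $I$ to $J$ and with $d(\theta)\in\{d_1,d_2\}$. The fiber has $k$ elements if $d(\theta)=d_k$.
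\item[(B2)] Long integral roots are inactive, and the long arrows make it a sheet.
\item[(B3)] For imaginary $e_i$, every element over $\theta$ is joined to every element over $s_{e_i}\theta$. A short real or imaginary reflection acts nontrivially on a two-element fiber exactly when its root is active.
\end{enumerate}
\end{definition}

\begin{proposition}\label{bicolor}
In degree two, each component is the product of a component of a bicolored system and a component of some $\I(R'',\kappa)$. Every component of a bicolored system is tame.
\end{proposition}

\begin{proof}
Here $\{b_+,b_-\}=\{0,\frac12\}$. Let $I$ and $J$ consist of the indices with $\lambda_i+\frac12\equiv b_+$ and $\lambda_i+\frac12\equiv b_-$ respectively. Then $R_{1/2}=B_{I\cup J}\times R''$ with $R''$ long, and Proposition \ref{rigid} splits off $R''$.

Fix $\theta$ on the indices outside $I\cup J$, none of which is imaginary. By \eqref{congB}, the remaining conditions are that pairs join $I$ to $J$ and that $p-q=2d(\theta)\pm1$.

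Let $k$ be the total number of real indices. Lifts of even subsets $A,A'$ have commutator $(-1)^{|A\cap A'|}$. So for $k>0$ the fiber is the set of simple modules of an even Clifford algebra on $k$ generators. It has two elements for even $k$ and one for odd $k$. For $k=0$ there are two $K$-classes, each with one parameter. This proves (B1). Property (B2) follows from Propositions \ref{basic} and \ref{double} and Lemma \ref{ranktwo}. Property (B3) follows from Proposition \ref{basic}, since a string of three parameters exhausts the two fibers.

A bicolored system is determined up to isomorphism by $(I,J,d_1,d_2)$. Indeed, a minimal involution has no pairs, since the real root of a pair is nonintegral. Its centralizer in $W_0$ is thus generated by real and imaginary reflections, whose action is prescribed. Lemma \ref{sheet} gives an isomorphism of sheets, and (B3) shows that it respects the short arrows.

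Every nonempty bicolored system occurs. Define $p,q\ge0$ by $p+q=2m+1$ and $p-q=d_1+d_2$. Apply the computation above to $\tSpin(p+r,q+r)$, with $r$ extra real indices whose coordinates are generic rational numbers. One of $r=2,3$ puts the two-element fibers over $d_2$. By Lemma \ref{subgroup}, the components so obtained are components for a Levi subgroup of type $B_m$.

Finally, negating the involutions and reversing the arrows gives the bicolored system with $d_k'=|I|-|J|-d_k$.
\end{proof}

When $n$ is even and $\lambda$ is half-integral, the dual system needs $r$ even. This accounts for the connected dual groups in \cite{C}.

Now let the degree be greater than two. Then $q=2$, $2b_+\equiv0$ and $2b_-\not\equiv0$. Define $I$ as above. All but at most two indices are imaginary in $V_+$, so $|I|\ge n-2$.

\case{I} $I=\{2,\dots,n\}$ and $\lambda_1+\frac12\equiv\pm b_-$. These components are holomorphic, and we put $\varpi_0=e_1$.

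\case{II} $|I|\ge n-1$, and Case I does not hold for any ordering of the indices. By \eqref{congB} there are no pairs and no imaginary indices in $V_-$. An index outside $I$ is always real. There are either two real indices, with a fiber of size two, or one, with a fiber of size one. So we obtain the bicolored system with $J=\emptyset$, $d_1=n-1$ and $d_2=n-2$. An integral short root outside $I$ contributes a one-point factor, which is a component for $\SL(2,\R)$.

\case{III} $I=\{3,\dots,n\}$. The indices in $I$ are always imaginary in $V_+$, and the indices $1,2$ are both real or form a pair. Each of the two involutions with a pair carries at most one parameter. The only arrows start at these parameters, and their labels are nonintegral. If one of them exists, the other exists exactly when $e_1$ or $e_2$ is integral. That reflection then exchanges them and fixes their targets, so the targets coincide.

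This description does not depend on $n$. Hence the component is the product of the component for the compact group of type $B_I$ and a component for a cover of $\Spin(3,2)=\Sp(4,\R)$. Section \ref{ssC} applies to the latter.

\subsection{Type $F_4$}
Here $G$ is split, the degree is two, and $R_{1/2}$ is closed. If the short roots of $R_{1/2}$ are mutually orthogonal up to sign, then $R_{1/2}$ lies in a subsystem $B_4$. Lemma \ref{subgroup} then reduces us to $\tSpin(5,4)$. Otherwise the short roots lie in a single factor $R'$, of type $A_2$, $C_3$ or $F_4$, and Proposition \ref{rigid} splits off the other factors.

For $A_2$ and $C_3$, Lemma \ref{subgroup} gives a component for a split Levi subgroup. In type $A_2$ that group is the product of $\SL(3,\R)$ and its centralizer, so the component is one for $\SL(3,\R)$. In type $C_3$ the product of $\widetilde{\Sp}(6,\R)$ and its centralizer has index two. The other coset inverts the center $\Z_4$ of $\widetilde{\Sp}(6,\R)$, so it moves every genuine central character. Induction therefore identifies the component with one for $\widetilde{\Sp}(6,\R)$, which was treated in Section \ref{ssC}.

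Suppose now that $R_{1/2}=F_4$. The long arrows make the genuine parameters a sheet. For the split Cartan subgroup, $H_K$ is the product of a quaternion group and $\Z_2^2$, and its center is generated by $-1$ and the $m_\sigma$ with $\sigma$ short \cite{ABPTV}. So the fiber over $-1$ has four elements, and each short root $\sigma$ is active at exactly two of them. The character $\sigma|_{H_K}$ is nontrivial on the center, so $s_\sigma$ exchanges these two.

Since $G$ is split, every imaginary root system has a basis of noncompact roots. It follows that the fiber over $-s_\sigma$ is a point. It also follows that every parameter ascends by long arrows until no long imaginary root remains, that is, to $-1$ or to some $-s_\sigma$. Call the parameter \emph{even} or \emph{odd} accordingly. This is the parity of the number of short reflections in $\theta$.

Even fibers thus have four elements, and odd fibers have one. Each short string consists of two even parameters and one odd one. So a short real or imaginary root is active at an even parameter exactly when its reflection moves that parameter.

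\case{I} $\lambda$ is integral. There are no long arrows, so the involutions are $-1$ and the twelve $-s_\sigma$. The Weyl group acts on the fiber over $-1$ through its quotient $S_3$. Adjacent short roots give transpositions with exactly one moved point in common, so the orbits have sizes one and three.

The fixed point is anti-isomorphic to the component for compact $F_4$. The other fifteen parameters are anti-isomorphic to the parameters of $F_{4(-20)}$ at integral $\lambda$. Indeed, these consist of three discrete series, permuted through $S_3$, and one parameter over each $s_\sigma$, joined to the two discrete series that $s_\sigma$ moves.

\case{II} $\lambda$ is not integral. The long roots fall into three classes of type $A_1^4$. One class is integral, so $R_0=C_4$. The four arrows from another class identify the fibers over $-1$ and $1$. By Lemma \ref{sheet}, these fibers consist of the maximal and the minimal even parameters.

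The group $W_0$ acts on both fibers through its quotient $S_4$. Write a root of the chosen class as a sum $\sigma+\sigma'$ of short roots. Then $z=s_\sigma s_{\sigma'}$ maps to a double transposition. Over $1$ exactly one of $\sigma,\sigma'$ is noncompact, so $z$ acts nontrivially. It commutes with the four chosen arrows, so it also acts nontrivially over $-1$. Both fibers are therefore faithful $S_4$-sets of size four, and so they are isomorphic.

Lemma \ref{sheet} now gives an anti-automorphism $\Psi$ of the even sheet. It preserves activity of short roots, by the criterion above. An odd parameter over $\theta$ has a short noncompact root $\sigma$, which leads to an even parameter $\gamma$. The $\sigma$-neighbor of $\Psi\gamma$ is an odd parameter over $-\theta$. Since odd parameters are determined by their involutions, $\Psi$ extends to an anti-automorphism of the whole system. This completes the proof of Theorem \ref{factor}.

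\section{Duality}\label{secDuality}

\subsection{Holomorphic Components}
For a holomorphic component, $\varpi_0$ is orthogonal to all integral roots.

\begin{proposition}\label{holo}
Suppose $\varpi_0\in\overline C$. Each block in a holomorphic component has a bijection $\Psi$ onto a closed subset of a block of a linear group that satisfies \eqref{dual} and complements $\tau$-invariants.
\end{proposition}

\begin{proof}
The weight $\varpi_0$ defines a projection from $X$ to the variety of Lagrangian subspaces in type $C$, or of isotropic lines in type $B$. This variety has two $K$-fixed points $o,o'$. By \eqref{congC} or \eqref{congB}, there is a discrete series parameter $\gamma_0$ with character $\chi$ whose orbit is the fiber over one of them, say $o$. Let $\Omega\subset X$ be the preimage of the open cell of points opposite to $o'$.

We claim that all orbits of the component lie in $\Omega$. Let $v_i$ be the weight vectors of the natural module. In type $C$, \eqref{congC} shows that $v_i\in o$ for imaginary $i$. It also shows that the Cartan involution sends the other $v_i$ into the span of the opposite weight vectors. So the span of the $v_i$ meets $o'$ trivially. In type $B$, the projection of $v_1$ to $V_-$ is nonisotropic if the index $1$ is real, and otherwise it spans $o$ by \eqref{congB}. In either case $v_1$ is not orthogonal to $o'$. This proves the claim.

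Choose a rational $t$ such that $\mu+t\varpi_0$ is integral, regular and dominant. On $\Omega$ the line bundle of $\varpi_0$ has a nowhere vanishing section that is an eigenvector for $K$. Tensoring with its $t$th power is an equivalence between $\mu$-twisted and $(\mu+t\varpi_0)$-twisted modules on $\Omega$, equivariant for a finite cover of $K$. It multiplies $\chi$ by a fixed character. It sends $\gamma_0$ to a discrete series with integral parameter, so the new character is trivial.

Restriction to $\Omega$ is exact, and it preserves the standard and irreducible sheaves attached to orbits in $\Omega$. Our block therefore embeds in a block of $G_{\rm lin}$, preserving $m$ and $\tau$. Suppose $\gamma$ is in the image and $m(\gamma,\delta)\neq0$ for $G_{\rm lin}$. Then $Q_\delta\subset\Omega$ because $\Omega$ is open, and so $\delta$ is in the image too. Hence the embedding also preserves $M$, and Theorem \ref{vogan} carries its image to a closed set.
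\end{proof}

The next statement explains why these components need separate treatment.

\begin{proposition}\label{obstruction}
For each exceptional central character of a simple group, there is a component that is not anti-isomorphic to a component for any group, over any supporting subsystem.
\end{proposition}

\begin{proof}
Take the component of a holomorphic discrete series. Put $\alpha=e_1+e_2$ in type $C$ and $\alpha=e_1$ in type $B$. This root is nonintegral and active at the discrete series, so it lies in every supporting subsystem. On the maximally split Cartan subgroup it is real. It is inactive there, because the source of an arrow would violate \eqref{congC} or \eqref{congB}. An anti-isomorphism would produce an inactive nonintegral imaginary root, contradicting Proposition \ref{basic}(a).
\end{proof}

\subsection{Character Multiplicity Duality}\label{ssFinal}

\begin{lemma}\label{partial}
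The classes $\std^S(\gamma)$ and $\irr(\gamma)$, for $\gamma\in\D^S$, are bases of the same group. The matrix $M$ of $\D^S$ is the corresponding submatrix of the ordinary matrix $M$.
\end{lemma}

\begin{proof}
Stratify $X_S$ by $K$-orbits and pull back. This expresses each $\irr(\delta)$, for $\delta\in\D^S$, unitriangularly in terms of the $\std^S(\gamma)$. For $\gamma\in\D^S$ the orbit $Q_\gamma$ is open in $\pi^{-1}\pi(Q_\gamma)$. So $\std^S(\gamma)-\std(\gamma)$ involves only orbits that are not open in this preimage, and these carry no parameter of $\D^S$. The coefficients of $\std^S(\gamma)$ and $\std(\gamma)$ in $\irr(\delta)$ therefore agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Blocks and their matrices are compatible with products and with passing to a finite cover. So we may take $G$ simple. By Lemma \ref{rational}, the regular matrices and $\tau$-invariants can be computed with $\lambda$ rational.

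If a holomorphic factor occurs in Theorem \ref{factor}, its weight $\varpi_0$ depends only on $\Lambda$ and $\zeta$. Let $\varpi\in\Z R$ be a large positive multiple of $\varpi_0$, and replace $\mu$ by $\mu+\varpi$. The chamber $C$ attached to $\mu$ then induces a chamber for that factor with $\varpi_0$ in its closure. If no holomorphic factor occurs, put $\varpi=0$.

The block $\B\subset\D_\mu$ lies in a block $\B_{\rm reg}$ for the chamber $C$. By Theorems \ref{factor} and \ref{compare}(a), $\B_{\rm reg}$ is a product of blocks of the factors. Dualize each of these by Theorem \ref{vogan}, Theorem \ref{compare}(b) or Proposition \ref{holo}. We obtain $G^\vee$ and a bijection $\Psi$ on $\B_{\rm reg}$ that satisfies \eqref{dual} and complements $\tau$-invariants. Its image is a block if there is no holomorphic factor, and a closed subset of a block in any case.

Since $\tau$-invariants are complemented, $\Psi$ maps $\B_{\rm reg}\cap\D_\mu$ onto $\Psi(\B_{\rm reg})\cap\D^S$. On the first set, $m$ is a submatrix of the regular $m$. On the second, $M$ is a submatrix of the regular $M$, by Lemma \ref{partial}. So the second identity of \eqref{dual} holds for $\D_\mu$ and $\D^S$. Both sets are closed, so inverting the matrices gives the first identity. These identities match the blocks within the two sets, and we take $\B^\vee=\Psi(\B)$.
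\end{proof}

\begin{example}
Let $G$ be a cover of $\Spin(3,2)$, and take a central character of degree greater than two in Case I of Section \ref{ssB}. The only positive integral root is $e_2$. There are six parameters, with arrows
\[
\begin{array}{|c|c|}\hline
\text{root}&\text{arrows}\\ \hline
e_1-e_2&\gamma_0\to\gamma_1,\quad\gamma_2\to\gamma_4\\
e_1+e_2&\gamma_0\to\gamma_2,\quad\gamma_1\to\gamma_5\\
e_1&\gamma_0\to\gamma_3\\
e_2&\gamma_3\to\gamma_4,\gamma_5\\ \hline
\end{array}
\]
The root $e_1$ is real and inactive at $\gamma_4$ and $\gamma_5$, which is the obstruction of Proposition \ref{obstruction}. For $\mu_1>\mu_2>0$, Theorem \ref{bar} gives
\[
M=\left(\begin{array}{rrrrrr}
1&-1&1&1&-1&-1\\
&1&-1&-1&1&0\\
&&1&0&-1&0\\
&&&1&-1&-1\\
&&&&1&0\\
&&&&&1
\end{array}\right).
\]
Proposition \ref{holo} embeds these parameters in the twelve-element block of the linear group $\Sp(4,\R)$. Up to sign, the rows of $M$ list all composition factors of six standard modules for $\operatorname{SO}(3,2)$. If $\lambda_2\in\Z$, we may also take $\mu_2=0$. Then only $\gamma_1$ and $\gamma_3$ survive, and $\Psi\gamma_1,\Psi\gamma_3$ are the two dual parameters that come from the partial flag variety.
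\end{example}

\end{document}
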